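# An extension index for valuations and the Jonsson–Mustață conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every valuation computing an asymptotic jumping number of a graded sequence of ideals is quasi-monomial. This is the strong form of the Jonsson–Mustață conjecture, in all dimensions and with an arbitrary auxiliary ideal. In analogy with Inayama's characterization of flat metrics by the equality case of an $L^2$-extension index, we attach an extension index to a valuation. We show that it takes the value $1$ exactly for quasi-monomial valuations.

## 1. Introduction

### 1.1. The problem and previous results

Let $X$ be a regular, connected, separated, excellent scheme over $\mathbb Q$, for example a smooth complex variety. By a *valuation* we mean a nontrivial real valuation of its function field with a center on $X$. Write $A=A_X$ for the log discrepancy. A valuation is *quasi-monomial* if it is monomial in a regular system of parameters at some point of a regular proper birational model of $X$.

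Let $\mathfrak q$ be a nonzero ideal. Let $\mathfrak a_\bullet$ be a graded sequence of ideals, not all zero, and put $w(\mathfrak a_\bullet)=\inf_m w(\mathfrak a_m)/m$. The associated asymptotic jumping number is

$$
\operatorname{lct}^{\mathfrak q}(\mathfrak a_\bullet)=\inf_w\frac{A(w)+w(\mathfrak q)}{w(\mathfrak a_\bullet)}. \tag{1}
$$

When this number is finite, Jonsson and Mustață proved that some valuation *computes* it, that is, attains the infimum [JM12, Theorem A and §7].

**Conjecture** ([JM12, Conjectures B and 7.4]). *Suppose that $\operatorname{lct}^{\mathfrak q}(\mathfrak a_\bullet)<\infty$.*

- *Weak form: some quasi-monomial valuation computes it.*
- *Strong form: every valuation that computes it is quasi-monomial.*

The best previous results are the following.

- Jonsson and Mustață [JM12] proved both forms in dimension at most two, building on Favre–Jonsson [FJ05]. They also treated sequences of monomial ideals.
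- Xu [Xu20] proved the weak form for $\mathfrak q=\mathcal O_X$, on klt pairs of any dimension. His proof uses Birkar's boundedness of complements.

See [BGZ25] and [VI26] for recent accounts. To my knowledge, in dimension at least three the strong form was open even for $\mathfrak q=\mathcal O_X$, and the weak form was open for general $\mathfrak q$.

### 1.2. New results

**Theorem A.** *The strong form of the Jonsson–Mustață conjecture holds for all $X$, $\mathfrak a_\bullet$ and $\mathfrak q$ as above. Hence so does the weak form.*

Theorem B below resembles a result of Inayama [Ina22]. He defines the $L^2$-extension index of a Hermitian metric as the least normalized squared norm of a holomorphic section with a prescribed value at a point. He then shows that the equality case is rigid: the index is identically $1$ exactly when the metric is flat. We carry this definition over to valuations.

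Let $(R,\mathfrak m,\kappa)$ be an excellent regular local $\mathbb Q$-algebra, and let $v$ be a valuation centered at $\mathfrak m$ with $A(v)<\infty$. Write $w\ge v$ if $w(f)\ge v(f)$ for all $f\in R$. We regard $v$ as the point and $\{w:w\ge v\}$ as the disc. The value of $g\in R$ at the point is its initial form $\operatorname{in}(g)\in\operatorname{gr}_vR$. The valuative counterpart of the squared $L^2$ norm is

$$
\|g\|^2=\sup_{w\ge v}e^{-2(A(w)+w(g))}.
$$

For a nonzero homogeneous $\xi\in\operatorname{gr}_vR$, define the **extension index**

$$
L(v,\xi)=\inf\left\{\frac{\|g\|^2}{e^{-2(A(v)+\deg\xi)}}\ :\ g\in R,\ \operatorname{in}(g)=\xi\right\}\ \ge 1 .
$$

**Theorem B.** *The valuation $v$ is quasi-monomial if and only if $L(v,\xi)=1$ for some $\xi$.*

The new content is the "if" direction. It applies to many minimization problems besides (1), including problems on singular varieties. Consider either of two settings:

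1. $X$ is as in §1.1, and $A=A_X$.
2. $X$ is a normal variety over a field of characteristic zero, $K_X+\Delta$ is $\mathbb R$-Cartier, and $A=A_{X,\Delta}$.

In both, $w\ge v$ refers to the local ring of $X$ at the center of $v$. A function $\chi$ from valuations to $[0,\infty]$ is *monotone* if $w\ge v$ implies $\chi(w)\ge\chi(v)$.

**Theorem C.** *In either setting, let $\chi$ be monotone, let $\mathfrak q$ be a nonzero ideal, and let $0<\lambda<\infty$. Suppose that*

$$
A(w)+w(\mathfrak q)\ge\lambda\chi(w)\qquad\text{for all }w.
$$

*Then every valuation $v$ with $A(v)<\infty$ for which equality holds is quasi-monomial.*

Applications to klt pairs, stability thresholds and plurisubharmonic functions are given in §7.

### 1.3. Method

Suppose that $L(v,\xi)=1$. After a blow-up, we show that every homogeneous fraction $\phi$ whose degree is interior to the cone of values has the property that $\xi\phi$ extends to an element of $R$. Only finitely many independent initial forms of bounded degree can extend. This forces the value group to be a lattice and the cone to have a compact base. Comparing a lattice point count with Izumi's inequality then gives equality in Abhyankar's inequality.

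The definition of the index is modeled on that of [Ina22], where the equality case is also rigid; no theorem of that paper is used. The reformulation of (1) through valuations $w\ge v$ is due to [JM12, §7]. The exact sequence in §4 adapts the proofs of Skoda's theorem [Laz04, §9.6] and of the summation theorem for multiplier ideals [Mus02]. Proposition 5.2 is analogous to the classical fact that Jacobian ideals lie in the conductor [LS81].

## 2. Results used

In this section $X$ is as in §1.1. Projective log resolutions of nonzero ideals exist by Temkin's theorem; see [JM12, §1]. If $Y\to X$ is proper and birational with $Y$ regular, the relative canonical divisor $K_{Y/X}$ is effective and exceptional. We evaluate a valuation on a divisor using local equations at its center, and extend linearly to $\mathbb R$-divisors.

**(F1) Log discrepancy** [JM12, §5]. The function $A$ is positive and homogeneous, and $A(w)$ depends only on the local ring at the center of $w$. For $Y$ as above,

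$$
A_X(w)=A_Y(w)+w(K_{Y/X}).
$$

If $E$ is a reduced simple normal crossing divisor on $Y$, then $A_Y(w)\ge w(E)$. For each quasi-monomial $w$, equality holds for some $(Y,E)$.

**(F2) Izumi's inequality** [JM12, Proposition 5.10]. If $v$ has center $x$, then $v(f)\le A(v)\operatorname{ord}_x(f)$ for all nonzero $f\in\mathfrak m_x$.

**(F3) Abhyankar's inequality** [JM12, §3.2]. Let $v$ have center $x$, value group $\Gamma$ and residue field $\kappa(v)$. Then

$$
\dim_{\mathbb Q}(\Gamma\otimes\mathbb Q)+\operatorname{trdeg}(\kappa(v)/\kappa(x))\le\dim\mathcal O_{X,x}.
$$

Equality holds if and only if $v$ is quasi-monomial.

**(F4) Approximation** [JM12, Introduction and §6]. For a nonzero ideal $\mathfrak a$, put $\operatorname{lct}^{\mathfrak q}(\mathfrak a)=\inf_w (A(w)+w(\mathfrak q))/w(\mathfrak a)$. If all $\mathfrak a_m$ are nonzero, then

$$
\operatorname{lct}^{\mathfrak q}(\mathfrak a_\bullet)=\lim_{m\to\infty}m\operatorname{lct}^{\mathfrak q}(\mathfrak a_m).
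$$

**(F5) Local vanishing.** Let $X=\operatorname{Spec}R$, with $R$ an excellent regular local $\mathbb Q$-algebra. Let $Y\to X$ be a projective log resolution of a nonzero ideal $\mathfrak a$, with $\mathfrak a\mathcal O_Y=\mathcal O_Y(-F)$. For every rational $c>0$,

$$
H^1\bigl(Y,\mathcal O_Y(K_{Y/X}-\lfloor cF\rfloor)\bigr)=0 .
$$

For local rings of smooth varieties, (F5) is the classical theorem [Laz04, Theorem 9.4.1]. In general it is a case of Murayama's relative Kawamata–Viehweg theorem [Mur25], since $-F$ is nef and big over $X$. When the ambient space is a variety, our proofs use only the classical case.

## 3. Optimal extensions

In §§3–5, $(R,\mathfrak m,\kappa)$ and $v$ are as in Theorem B. Put $X=\operatorname{Spec}R$, $n=\dim R$, $K=\operatorname{Frac}R$ and $\Gamma=v(K^*)$. Define

$$
\mathbb K=\bigoplus_{\gamma\in\Gamma}\mathbb K_\gamma,\qquad
\mathbb K_\gamma=\frac{\{f\in K:v(f)\ge\gamma\}}{\{f\in K:v(f)>\gamma\}} .
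$$

For $f\in K^*$, let $\operatorname{in}(f)$ be its class in $\mathbb K_{v(f)}$. The ring $\mathbb K$ is a domain in which every nonzero homogeneous element is invertible. Each $\mathbb K_\gamma$ is one-dimensional over $\mathbb K_0=\kappa(v)$.

The ring $G=\operatorname{gr}_vR$ is the subring of $\mathbb K$ spanned by initial forms of elements of $R$. We have $G_0=\kappa$, and every homogeneous element of $\mathbb K$ is a quotient of homogeneous elements of $G$.

For real $T>0$, let $\mathfrak v_T=\{f\in R:v(f)\ge T\}$. This ideal contains a power of $\mathfrak m$, because $v(\mathfrak m)>0$. Therefore

$$
\mathcal H(T):=\operatorname{length}(R/\mathfrak v_T)=\sum_{\gamma<T}\dim_\kappa G_\gamma<\infty. \tag{2}
$$

The ideals $\mathfrak v_m$, for integers $m\ge1$, form a graded sequence $\mathfrak v_\bullet$. For $0\ne f\in\mathfrak m$ we have $f^{\lceil m/v(f)\rceil}\in\mathfrak v_m$. Hence every valuation $w$ on $X$ satisfies

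$$
w(f)\ \ge\ \frac{m}{\lceil m/v(f)\rceil}\cdot\frac{w(\mathfrak v_m)}{m}. \tag{3}
$$

The first factor on the right is independent of $w$ and tends to $v(f)$ as $m\to\infty$.

Call a nonzero element $g\in R$ **optimal** for $v$ if

$$
A(w)+w(g)\ge A(v)+v(g)\qquad\text{for all }w\ge v. \tag{4}
$$

**Lemma 3.1.**

1. *$L(v,\xi)=1$ if and only if $\xi=\operatorname{in}(g)$ for some optimal $g$.*
2. *If $g$ is optimal, then $\operatorname{lct}^{(g)}(\mathfrak v_\bullet)\ge A(v)+v(g)$.*

*Proof.* Put $\Lambda(f)=\inf_{w\ge v}(A(w)+w(f))$. Then $\|f\|^2=e^{-2\Lambda(f)}$ and

$$
v(f)\le\Lambda(f)\le A(v)+v(f).
$$

A nonzero $f$ is optimal exactly when the second inequality is an equality. For the first assertion it therefore suffices to show that the infimum defining $L(v,\xi)$ is attained.

Let $t=A(v)+\deg\xi$. For $\mu\le t$, the sets $\{f:\Lambda(f)\ge\mu\}$ form a chain of ideals containing $\mathfrak v_t$. By (2) this chain has finitely many distinct members. So $\Lambda$ takes finitely many values in $[0,t]$, and the infimum is attained.

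For the second assertion, let $w$ satisfy $\mu:=w(\mathfrak v_\bullet)>0$. Letting $m\to\infty$ in (3) gives $w/\mu\ge v$. By (4) and homogeneity, $A(w)+w(g)\ge\mu(A(v)+v(g))$. ∎

## 4. A division lemma

The following lemma is the main step.

**Lemma 4.1.** *Let $g$ be optimal for $v$. Let $a,b\in R$ be nonzero, and suppose that*

$$
\operatorname{in}(b)^N=\operatorname{in}(a)^{N+1}
$$

*for some integer $N\ge1$. Then there is $h\in R$ with $v(gb-ah)>v(gb)$.*

*Proof.* **Step 1: constants.** Put

$$
t=A(v)+v(g),\qquad \alpha=v(a),\qquad \theta=1/N,\qquad c=b^N-a^{N+1}.
$$

The hypothesis gives $v(b)=(1+\theta)\alpha$ and $v(c)>(N+1)\alpha$, where $v(0)=\infty$. Choose a rational number $\beta$, and then a rational number $s$, such that

$$
\alpha<\beta<\frac{v(c)}{N+1},\qquad 0<s<t,\qquad s+\theta\beta>t+\theta\alpha. \tag{5}
$$

Fix an integer $m$ so large that every divisorial valuation $w$ satisfies

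$$
A(w)+w(g)>s\,\frac{w(\mathfrak v_m)}m, \tag{6}
$$

$$
w(c)\ge(N+1)\beta\,\frac{w(\mathfrak v_m)}m. \tag{7}
$$

Such an $m$ exists. By Lemma 3.1 and (F4), $m\operatorname{lct}^{(g)}(\mathfrak v_m)>s$ for large $m$. This gives (6) when $w(\mathfrak v_m)>0$; otherwise (6) follows from $A(w)>0$. Inequality (7) is trivial if $c=0$, and otherwise follows for large $m$ from (3) and (5).

**Step 2: a resolution.** Choose an integer $k\ge1$ with $k\beta/m\in\mathbb Z$. Let $Y\to X$ be a projective log resolution of the product

$$
(a)\cdot\mathfrak v_m\cdot\bigl((a^k)+\mathfrak v_m^{\,k\beta/m}\bigr).
$$

Each of the three factors becomes invertible on $Y$. Define effective $\mathbb Q$-divisors $D,H,M$ by

$$
D=\operatorname{div}_Y(a),\qquad \mathfrak v_m\mathcal O_Y=\mathcal O_Y(-mH),\qquad M=\min(D,\beta H),
$$

where the minimum is taken coefficientwise. All three are supported on one reduced simple normal crossing divisor $E$.

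The ideal $\mathcal O_Y(-kD)+\mathcal O_Y(-k\beta H)$ is invertible. If two elements of a local ring generate a principal ideal, then one of them generates it. Consequently,

$$
\text{near each point of }Y,\text{ either }M=D\text{ or }M=\beta H. \tag{8}
$$

We have $v(H)=v(\mathfrak v_m)/m\ge1$. Applying (8) at the center of $v$ gives

$$
v(M)=\min\{\alpha,\beta v(H)\}=\alpha. \tag{9}
$$

**Step 3: an exact sequence.** Set

$$
\begin{aligned}
P&=sH+D+\theta M, &\qquad B_-&=sH+(1+\theta)M,\\
Q&=sH+M+\theta\beta H, & B_+&=(s+\theta\beta)H+D.
\end{aligned}
$$

Both $P$ and $Q$ lie between $B_-$ and $B_+$. Where $M=D$, we have $(P,Q)=(B_-,B_+)$. Where $M=\beta H$, we have $(P,Q)=(B_+,B_-)$.

For a $\mathbb Q$-divisor $B$, write $\mathcal F(B)=\mathcal O_Y(K_{Y/X}-\lfloor B\rfloor)$, viewed as a sheaf of rational functions. By (8), the sequence

$$
0\longrightarrow\mathcal F(B_+)\xrightarrow{\,u\mapsto(u,-u)\,}\mathcal F(P)\oplus\mathcal F(Q)\xrightarrow{\,(p,q)\mapsto p+q\,}\mathcal F(B_-)\longrightarrow0
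$$

is exact. Since $D$ is an integral principal divisor,

$$
\mathcal F(B_+)\cong\mathcal O_Y\bigl(K_{Y/X}-\lfloor(s+\theta\beta)H\rfloor\bigr).
$$

Thus $H^1(Y,\mathcal F(B_+))=0$, by (F5) applied to $\mathfrak v_m$. Every global section of $\mathcal F(B_-)$ is therefore a sum of global sections of $\mathcal F(P)$ and $\mathcal F(Q)$.

**Step 4: $gb$ is a section of $\mathcal F(B_-)$.** Let $w$ be the order of vanishing along any prime divisor of $Y$. From $b^N=a^{N+1}+c$ and (7),

$$
Nw(b)\ge\min\{(N+1)w(a),\,w(c)\}\ge(N+1)w(M).
$$

So $w(b)\ge(1+\theta)w(M)$. Add (6), and use $A(w)=1+w(K_{Y/X})$, to obtain

$$
w(gb)+w(K_{Y/X})+1>w(B_-).
$$

The number $w(gb)+w(K_{Y/X})$ is an integer, so it is at least $\lfloor w(B_-)\rfloor$. This proves the claim. By Step 3,

$$
gb=p+q,\qquad p\in H^0(Y,\mathcal F(P)),\quad q\in H^0(Y,\mathcal F(Q)).
$$

**Step 5: the two summands.** Since $\lfloor P\rfloor\ge D$, the function $h=p/a$ belongs to $H^0(Y,\mathcal O_Y(K_{Y/X}))$. This module equals $R$, because $K_{Y/X}$ is effective and exceptional and $R$ is normal.

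For the other summand, $v(q)+v(K_{Y/X})\ge v(\lfloor Q\rfloor)$. By (F1), we also have $A_Y(v)\ge v(E)\ge v(Q-\lfloor Q\rfloor)$. Adding these inequalities and using (9) and (5) gives

$$
v(q)+A(v)\ \ge\ v(Q)\ \ge\ s+\alpha+\theta\beta\ >\ t+(1+\theta)\alpha\ =\ A(v)+v(gb).
$$

As $A(v)<\infty$, we conclude that $v(gb-ah)=v(q)>v(gb)$. ∎

## 5. Extension and counting

Throughout this section, assume that **$\kappa(v)$ is algebraic over $\kappa$**. We do not assume that this extension is finite, or that $\Gamma$ is finitely generated.

Let $V=\Gamma\otimes_{\mathbb Z}\mathbb R$ and $r=\dim V$. By (F3), $1\le r\le n$. We regard $\Gamma$ as a subgroup of $V$. The original inclusion $\Gamma\subset\mathbb R$ extends to a linear form $\ell:V\to\mathbb R$.

Let $C\subset V$ be the convex cone generated by $v(R\setminus\{0\})$. This semigroup generates $\Gamma$, so the interior $C^\circ$ is nonempty. It contains a point of $\Gamma\otimes\mathbb Q$, and hence, after scaling, a point of $\Gamma$. The form $\ell$ is nonnegative on $\overline C$.

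**Lemma 5.1.** *Let $\gamma\in\Gamma\cap C^\circ$ and $0\ne\phi\in\mathbb K_\gamma$. Then $\phi^N\in G$ for all sufficiently large integers $N$.*

*Proof.* Choose nonzero homogeneous elements $z_1,\dots,z_k\in G$ such that $\phi=z_1/z_2$ and such that $\gamma$ lies in the interior of

$$
C'=\sum_i\mathbb R_{\ge0}\deg z_i\subset V.
$$

To arrange the second condition, take a simplex in $C$ with $\gamma$ in its interior. Each vertex is a nonnegative combination of finitely many degrees of elements of $G$.

Let $G'=\kappa[z_1,\dots,z_k]\subset G$. Let $\Sigma\subset\mathbb K$ be the set of Laurent monomials in the $z_i$ whose degree lies in $C'$.

Every $\psi\in\Sigma$ is integral over $G'$. Indeed, $\deg\psi$ is a rational point of the rational cone $C'$, so it is a nonnegative rational combination of the $\deg z_i$. Hence $\psi^j=uz^I$ for some $j\ge1$, some $I\in\mathbb Z_{\ge0}^k$ and some $u\in\mathbb K_0=\kappa(v)$. The element $u$ is algebraic over $\kappa$, so $\psi^j$, and with it $\psi$, is integral over $G'$.

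The ring $G'$ is a finitely generated domain over a field, so its normalization is a finite $G'$-module. The submodule generated by $\Sigma$ is therefore generated by finitely many elements of $\Sigma$. Clearing their denominators gives a monomial $d$ in the $z_i$ with $d\Sigma\subset G'$.

Since $\gamma$ is interior to $C'$, we have $N\gamma-\deg d\in C'$ for all large $N$. For such $N$ we have $\phi^N/d\in\Sigma$, and so $\phi^N\in G'$. ∎

**Proposition 5.2.** *If $g$ is optimal for $v$, then*

$$
\operatorname{in}(g)\,\mathbb K_\gamma\subset G\qquad\text{for every }\gamma\in\Gamma\cap C^\circ .
$$

*Proof.* Let $0\ne\phi\in\mathbb K_\gamma$. By Lemma 5.1 there are $N\ge1$ and $a,b\in R$ with $\operatorname{in}(a)=\phi^N$ and $\operatorname{in}(b)=\phi^{N+1}$. Lemma 4.1 gives $h\in R$ with $\operatorname{in}(gb)=\operatorname{in}(ah)$. Dividing by $\phi^N$ yields $\operatorname{in}(g)\phi=\operatorname{in}(h)\in G$. ∎

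The same element $g$ works for every $\gamma$. This uniformity is what makes the next count possible.

**Proposition 5.3.** *If $v$ admits an optimal element, then $r=n$.*

*Proof.* Let $g$ be optimal, and put $e=[\kappa(v):\kappa]\in\mathbb N\cup\{\infty\}$. Multiplication by $\operatorname{in}(g)$ is injective. Hence Proposition 5.2 and (2) give, for every $T>0$,

$$
\sum_{\gamma\in\Gamma\cap C^\circ,\ \ell(\gamma)<T}e\ \le\ \mathcal H(T+v(g))<\infty. \tag{10}
$$

Fix $\gamma_0\in\Gamma\cap C^\circ$, and let

$$
W=C^\circ\cap\{\ell<\ell(\gamma_0)+1\}.
$$

By (10), $e$ is finite and $W\cap\Gamma$ is finite. Since $W$ is an open neighborhood of $\gamma_0$, the subgroup $\Gamma\subset V$ has an isolated point and so is discrete. It spans $V$, and is therefore a lattice of rank $r$.

We claim that $\ell>0$ on $\overline C\setminus\{0\}$. Suppose instead that $0\ne u\in\overline C$ and $\ell(u)=0$. Since $C^\circ+\overline C\subset C^\circ$, we have $W+\mathbb R_{\ge0}u\subset W$.

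Fix a norm on $V$, and choose $\rho>0$ so that $W$ contains the ball of radius $\rho$ about $\gamma_0$. The torus $V/\Gamma$ is compact. So there are arbitrarily large integers $j$ and elements $\delta_j\in\Gamma$ with $|\delta_j-ju|<\rho$. The points

$$
\gamma_0+\delta_j=\bigl(\gamma_0+(\delta_j-ju)\bigr)+ju
$$

form an unbounded subset of the finite set $W\cap\Gamma$. This contradiction proves the claim.

It follows that $Z=\overline C\cap\{\ell\le1\}$ is compact. Each $G_\gamma$ has dimension at most $e$ over $\kappa$, and vanishes unless $\gamma\in C$. Thus

$$
\mathcal H(T)\le e\cdot\#(\Gamma\cap TZ)=O(T^r)\qquad(T\to\infty). \tag{11}
$$

On the other hand, (F2) gives $\mathfrak v_T\subset\mathfrak m^j$ for $j=\lceil T/A(v)\rceil$. Since $R$ is regular of dimension $n$,

$$
\mathcal H(T)\ge\binom{j+n-1}{n}\ge\frac{T^n}{n!\,A(v)^n}. \tag{12}
$$

Comparing (11) and (12) gives $r\ge n$. Hence $r=n$. ∎

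## 6. Proofs of the theorems

### Proof of Theorem B

**Index $1$ implies quasi-monomial.** By Lemma 3.1 there is an optimal element $g\in R$. We reduce to the situation of §5 by passing to a higher model, as in [JM12, §7].

By (F3), $d=\operatorname{trdeg}(\kappa(v)/\kappa)$ is finite. Choose fractions $u_i=p_i/q_i$ for $1\le i\le d$, with $p_i,q_i\in R$ and $v(u_i)=0$, whose residues form a transcendence basis. Let $Y\to X=\operatorname{Spec}R$ be a log resolution of $\prod_i(p_i,q_i)$, taking $Y=X$ if $d=0$. Let $R'$ be the local ring of $Y$ at the center of $v$.

For each $i$, either $u_i$ or $u_i^{-1}$ lies in $R'$. Since its value is zero, it is a unit of $R'$. Thus $\kappa(v)$ is algebraic over the residue field of $R'$, and that field has transcendence degree $d$ over $\kappa$. The dimension formula for the universally catenary ring $R$ gives $\dim R'=n-d$.

Let $J\in R'$ be a local equation of $K_{Y/X}$. If $w\ge v$ on $R'$, then $w\ge v$ on $R$. By (F1) and (4),

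$$
A_Y(w)+w(gJ)=A_X(w)+w(g)\ge A_X(v)+v(g)=A_Y(v)+v(gJ).
$$

So $gJ$ is optimal for $v$ on $R'$, and $A_Y(v)<\infty$. Proposition 5.3, applied to $R'$, gives $\dim_{\mathbb Q}(\Gamma\otimes\mathbb Q)=n-d$. By (F3), $v$ is quasi-monomial.

**Quasi-monomial implies index $1$.** By (F1), there is a pair $(Y,E)$ such that the effective divisor $B=K_{Y/X}+E$ satisfies $A(w)\ge w(B)$ for all $w$, with equality at $v$.

By Chow's lemma, $Y$ is dominated by the blow-up $Y'$ of a nonzero ideal $I\subset R$. Pull $B$ back to $Y'$, and write $I\mathcal O_{Y'}=\mathcal O_{Y'}(-F)$. This sheaf is ample, so $\mathcal O_{Y'}(-kF-B)$ is globally generated for large $k$. Its global sections form a fractional ideal $\mathfrak b$ of $R$, with

$$
w(\mathfrak b)=w(I^k)+w(B)\qquad\text{for all }w.
$$

Choose $0\ne f\in R$ with $f\mathfrak b\subset R$, and choose $g\in fI^k$ with $v(g)=v(fI^k)$. For $w\ge v$,

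$$
A(w)+w(g)\ge w(B)+w(fI^k)=w(f\mathfrak b)\ge v(f\mathfrak b)=A(v)+v(g).
$$

So $g$ is optimal, and $L(v,\operatorname{in}(g))=1$. ∎

### Proof of Theorem C

For every $w\ge v$, monotonicity gives

$$
A(w)+w(\mathfrak q)\ge\lambda\chi(w)\ge\lambda\chi(v)=A(v)+v(\mathfrak q). \tag{13}
$$

In the first setting, let $R$ be the local ring at the center of $v$. Choose $g\in\mathfrak qR$ with $v(g)=v(\mathfrak q)$. Since $w(g)\ge w(\mathfrak q)$, inequality (13) shows that $g$ is optimal. By Lemma 3.1 and Theorem B, $v$ is quasi-monomial over $\operatorname{Spec}R$. By (F3), it is quasi-monomial over $X$.

In the second setting, take a resolution $\pi:Y\to X$ and write $K_Y+\Delta_Y=\pi^*(K_X+\Delta)$. By definition,

$$
A_{X,\Delta}(w)=A_Y(w)-w(\Delta_Y).
$$

In particular, $A_Y(v)<\infty$. Let $R$ be the local ring of $Y$ at the center of $v$. Choose $g_1\in\mathfrak qR$ with $v(g_1)=v(\mathfrak q)$. Choose $0\ne g_2\in R$ such that $B=\operatorname{div}(g_2)+\Delta_Y$ is effective on $\operatorname{Spec}R$.

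Suppose that $w\ge v$ on $R$. Then (13) applies. Moreover $w(B)\ge v(B)$, because $R$ is factorial and $B$ is effective. Hence

$$
\begin{aligned}
A_Y(w)+w(g_1g_2)&=A_{X,\Delta}(w)+w(g_1)+w(B)\\
&\ge A_{X,\Delta}(v)+v(g_1)+v(B)\\
&=A_Y(v)+v(g_1g_2).
\end{aligned}
$$

So $g_1g_2$ is optimal, and we conclude as before. ∎

### Proof of Theorem A

Let $v$ compute $\lambda=\operatorname{lct}^{\mathfrak q}(\mathfrak a_\bullet)<\infty$. Since $v(\mathfrak a_\bullet)$ is finite, we have $A(v)<\infty$ and $\lambda>0$. The function $\chi(w)=w(\mathfrak a_\bullet)$ is monotone, so $v$ is quasi-monomial by Theorem C. This is the strong form. A computing valuation exists by [JM12, Theorem A and §7], so the weak form follows. ∎

## 7. Further consequences

**Corollary 7.1.** *Let $(X,\Delta)$ be a klt pair in characteristic zero and let $\mathfrak q$ be a nonzero ideal. Every valuation computing a finite jumping number $\operatorname{lct}^{\mathfrak q}(X,\Delta;\mathfrak a_\bullet)$ is quasi-monomial.*

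*Proof.* Apply Theorem C with $A=A_{X,\Delta}$ and $\chi(w)=w(\mathfrak a_\bullet)$. ∎

For $\mathfrak q=\mathcal O_X$, this strengthens the conclusion of [Xu20, Theorem 1.1] from one computing valuation to all of them.

Now let $(X,\Delta)$ be a projective klt pair over an algebraically closed field of characteristic zero, and let $\mathcal L$ be a big line bundle. Following [BJ20], put

$$
T(w)=\sup\{w(s)/m:\ m\ge1,\ 0\ne s\in H^0(X,\mathcal L^m)\},
$$

$$
S(w)=\lim_{m\to\infty}\frac1{m\,h^0(X,\mathcal L^m)}\int_0^\infty\dim\{s\in H^0(X,\mathcal L^m):w(s)\ge\tau\}\,d\tau .
$$

The thresholds $\alpha$ and $\delta$ are the infima of $A_{X,\Delta}/T$ and $A_{X,\Delta}/S$ over valuations of finite log discrepancy. Both are positive and finite. The existence of a quasi-monomial minimizer for each is proved in this generality in [QM26].

**Corollary 7.2.** *Every valuation computing $\alpha(X,\Delta,\mathcal L)$ or $\delta(X,\Delta,\mathcal L)$ is quasi-monomial.*

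*Proof.* If $w\ge v$, then $w(s)\ge v(s)$ for every section $s$ of every $\mathcal L^m$. So $S$ and $T$ are monotone. Apply Theorem C with $\mathfrak q=\mathcal O_X$. ∎

Finally, let $\varphi\not\equiv-\infty$ be a plurisubharmonic germ at $0\in\mathbb C^n$, with multiplier ideals $\mathcal I(m\varphi)\subset\mathcal O_{\mathbb C^n,0}$. As in [JM14], put $w(\varphi)=\sup_m w(\mathcal I(m\varphi))/m$.

**Corollary 7.3.** *Let $\mathfrak q\subset\mathcal O_{\mathbb C^n,0}$ be a nonzero ideal. Suppose that*

$$
\inf_{A(w)<\infty}\frac{A(w)+w(\mathfrak q)}{w(\varphi)}
$$

*is positive and finite. Then every valuation attaining this infimum is quasi-monomial.*

*Proof.* The ring $\mathcal O_{\mathbb C^n,0}$ is regular and excellent, and $w\mapsto w(\varphi)$ is monotone. Apply Theorem C. ∎
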